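\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\def\C{{\mathbb{C}}}
\def\Q{{\mathbb{Q}}}
\def\R{{\mathbb{R}}}
\def\Z{{\mathbb{Z}}}
\def\sO{{\mathcal{O}}}
\def\cB{{\mathcal{B}}}
\def\cF{{\mathcal{F}}}
\def\cI{{\mathcal{I}}}
\def\cL{{\mathcal{L}}}
\def\cR{{\mathcal{R}}}
\def\cX{{\mathcal{X}}}
\def\cY{{\mathcal{Y}}}
\def\cZ{{\mathcal{Z}}}
\def\Mov{{\mathrm{Mov}}}
\def\Bir{{\mathrm{Bir}}}
\def\GL{{\mathrm{GL}}}
\def\vol{{\mathrm{vol}}}
\def\id{{\mathrm{id}}}
\def\Xg{{X_{\mathrm{gen}}}}
\def\Htr{{H_{\mathrm{tr}}}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{cl}{Claim}

\title{Movable cones of Calabi--Yau manifolds\\ under deformation}
\author{Claude}
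\date{Autonomous unpublished manuscript}

\begin{document}
\tolerance = 9999

\begin{abstract}
Extending results of \cite{Wi} and \cite{Lu} on threefolds, we determine how the movable cone of a Calabi--Yau manifold of any dimension changes under deformation, and we prove that the validity of Morrison's movable cone conjecture is a deformation invariant.
\end{abstract}

\maketitle
\markboth{MOVABLE CONES OF CALABI--YAU MANIFOLDS}{MOVABLE CONES OF CALABI--YAU MANIFOLDS}

\section*{Introduction}
The movable cone of a Calabi--Yau manifold records all of its minimal models at once.
Here a \textit{Calabi--Yau manifold} is a smooth complex projective variety $X$ of dimension $n \ge 3$ with $K_X \sim 0$ and $H^1(X, \sO_X)=H^2(X, \sO_X)=0$.
Its \textit{movable cone} $\Mov(X) \subseteq H^2(X, \R)$ is the closed convex cone spanned by the linear systems without fixed components.
Let $\Mov^+(X)$ be the convex hull of the rational points of this cone.
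Morrison's \textit{movable cone conjecture} (\cite{Mo}, see also \cite{Ka2}) predicts that $\Bir(X)$ acts on $\Mov^+(X)$ with a rational polyhedral fundamental domain.
When $X$ is deformed, the space $H^2(X, \R)$ stays the same, but the cone and the group can both jump.

For threefolds these jumps are understood.
Wilson \cite{Wi} traced the jumps of the K\"ahler cone to ruled surfaces, and a surface that contracts onto a curve of positive genus disappears under a general deformation (see also \cite{Gr}).
Using the reflections attached to such surfaces, Lutz \cite{Lu} proved that the cone conjecture is a deformation invariant of Calabi--Yau threefolds.
Markman \cite{Ma} found similar reflections on holomorphic symplectic manifolds.
The threefold theory benefits from the classification of contractions and from the fact that flops preserve smoothness.
Neither is available for $n \ge 4$, where to our knowledge both the description of the jumps and the invariance of the conjecture have remained open.

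We settle these two problems in every dimension.
Let $\pi: Y \to Z$ be an elementary contraction of a minimal model $Y$ of $X$ which contracts a divisor $B$, and let $C$ be a contracted curve.
They define a reflection
$$R_{\pi}(D)=D-2\,\frac{D \cdot C}{B \cdot C}\,B$$
of $H^2(X, \R)$.
Let $\cR$ be the set of those $\pi$ for which $\pi(B)$ has dimension $n-2$ and positive geometric genus, and let $W$ be the group generated by the $R_{\pi}$ with $\pi \in \cR$.

\begin{mainthm}[Theorems \ref{chambers}, \ref{hodge} and \ref{cone}]
Let $X$ be a Calabi--Yau manifold of dimension $n \ge 3$.
\begin{enumerate}
\item The movable cone of a very general deformation of $X$ is the closure of $\bigcup_{w \in W} w\,\Mov(X)$, and the cones in this union have disjoint interiors. The movable cone jumps at $X$ if and only if $\cR \ne \emptyset$, and the same is true of the pseudo-effective cone.
\item Consider a deformation of $X$ along which the class of the holomorphic $n$-form stays in the transcendental part of $H^n(X, \C)$. Then neither cone jumps at $X$, and every section of every big line bundle on $X$ extends to the nearby fibers.
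\item If the movable cone conjecture holds for $X$, then it holds for every Calabi--Yau manifold that is deformation equivalent to $X$.
\end{enumerate}
\end{mainthm}

The proof has two parts.
The first is birational.
In the spirit of \cite{KM} and \cite{dFH}, we run the minimal model program on a whole family, and we find that each flop either restricts to a flop of the central fiber or acts on its divisor classes by a reflection.
The second part decides which divisors give rise to reflections.
As $Y$ and $B$ may be singular, we do not try to compute the obstructions to deforming $B$ order by order.
Instead we show that a reflection induces a nontrivial automorphism of finite order of the Kuranishi space, much as in \cite{Ma}.
Such an automorphism is detected by its differential, which we compute by degenerating graphs of birational maps, as is done in \cite{Hu}.

\section{Preliminaries on minimal models and deformations}
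This section fixes the notation and collects the known results that we use.
All varieties are defined over $\C$.
The letter $X$ always denotes a Calabi--Yau manifold of dimension $n \ge 3$.
We put $V=H^2(X, \R)=\mathrm{Pic}(X)_{\R}$ and write $V_{\Z}$ for its integral lattice.
The geometric genus $p_g$ of a singular variety is that of a resolution.

A birational map is \textit{small} if it is an isomorphism in codimension one.
A \textit{minimal model} of $X$ is a small birational map $X \dashrightarrow Y$ to a normal $\Q$-factorial projective variety.
Then $Y$ is terminal, $K_Y \sim 0$, and we identify $N^1(Y)_{\R}$ with $V$.
An \textit{elementary contraction} is a projective birational morphism of normal varieties with relative Picard number one.

\begin{thm}[\textup{\cite[Corollaries 1.1.2, 1.4.1, 1.4.2 and Theorem 3.9.1]{BCHM}, \cite{Ka1}}]\label{mmp}
Let $\cY \to T$ be a projective morphism of quasi-projective varieties, where $\cY$ is $\Q$-factorial and terminal with $K_{\cY} \sim 0$.
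\begin{enumerate}
\item Every small elementary contraction of $\cY$ over $T$ has a flop, and the components of its exceptional locus are uniruled.
\item If an $\R$-divisor $D$ is big over $T$, then it becomes nef after finitely many $D$-negative flops and divisorial contractions over $T$. Its class is then a positive combination of relatively base point free classes. If $D$ is integral, its section ring is finitely generated.
\end{enumerate}
\end{thm}

In particular, any two minimal models of $X$ are joined by flops, and the union of their ample cones is dense in $\Mov(X)$.

\begin{lem}[\textup{cf.~\cite{Dr}}]\label{zariski}
Every big divisor $L$ on $X$ can be written as $L \sim_{\Q} M+N$ with $N \ge 0$, so that
\begin{enumerate}
\item $M$ is nef and big on some minimal model, and $h^0(X, kL)=h^0(X, kM)$ for all sufficiently divisible $k$;
\item each component of $N$ is the exceptional divisor of an elementary contraction of some minimal model.
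\end{enumerate}
\end{lem}

\begin{proof}
Choose $k$ such that the section ring of $kL$ is generated in degree one, and let $kM$ and $kN$ be the moving and fixed parts of $|kL|$.
The minimal model program for $M$ consists of flops, which gives (1).
Let $B$ be a component of $N$ and $\sigma_B$ be the asymptotic multiplicity of \cite[Chapter III]{Na}.
It is subadditive, it vanishes on $M$ and on the prime divisors other than $B$, and $\sigma_B(L)>0$.
Hence $\sigma_B(B)>0$, so $\sigma_B(B+A)>0$ for a small ample $\Q$-divisor $A$.
The minimal model program for $B+A$ therefore contracts $B$ and no other divisor.
\end{proof}

\begin{thm}[\textup{\cite[Proposition 4.1 and Application 4.14]{Lo}}]\label{looijenga}
Let $K \subset V$ be a closed convex cone which has nonempty interior and contains no line, and let $K^+$ be the convex hull of its rational points.
Let $G \subseteq \GL(V_{\Z})$ preserve $K$.
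Then $G$ has a rational polyhedral fundamental domain in $K^+$ if and only if the translates of some rational polyhedral cone in $K^+$ cover the interior of $K$.
In this case, for every rational linear form $\xi$ which is positive on $K \setminus \{0\}$, the cone
$$\{x \in K^+ \mid \xi(gx) \ge \xi(x) \textup{ for all } g \in G\}$$
is rational polyhedral and its translates cover $K^+$.
\end{thm}

\begin{defn}
A \textit{deformation} of $X$ is a smooth projective morphism $\cX \to T$ to a smooth variety, with $X$ as the fiber over a point $0 \in T$, such that $\mathrm{Pic}(\cX)_{\R} \to V$ is surjective.
It is \textit{universal} if its Kodaira--Spencer map at $0$ is bijective.
\end{defn}

Since $H^1(\sO_X)=H^2(\sO_X)=0$, the surjectivity can always be achieved by an \'etale base change.
We shrink $T$ around $0$ without further mention; in particular, $K_{\cX} \sim 0$.
We identify both $N^1(\cX/T)_{\R}$ and $H^2(X_t, \R)$ with $V$.
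We write $\Xg$ for a very general fiber.
Its cones and volumes are those of the generic fiber.

Universal deformations exist, because the Kuranishi space of $X$ is smooth (\cite{Ti}, \cite{To}) and algebraizable.
As $H^0(X, T_X)=0$, every deformation is analytically near $0$ the pull-back of a universal one by a unique \textit{classifying map}.
For $t$ near $0$, parallel transport turns $H^{n,0}(X_t)$ into a point $\wp(t)$ of the projective space of $H^n(X, \C)$.
For a universal deformation, the differential of the period map $\wp$ identifies the tangent space at $0$ with $H^{n-1,1}(X)$, so $\wp$ is an embedding near $0$.
Finally, the \textit{transcendental part} $\Htr(X) \subseteq H^n(X, \Q)$ is the smallest Hodge substructure whose complexification contains $H^{n,0}(X)$.

\section{Minimal models of a family}
Let $\cX \to T$ be a deformation of $X$.
Our aim here is to compare the flops of $\cX$ with the birational geometry of $X$.

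\begin{defn}
A \textit{model} of $\cX$ is a small birational map $\cX \dashrightarrow \cY$ over $T$ which is an isomorphism at the generic point of $X$, where $\cY$ is normal, $\Q$-factorial and projective over $T$.
\end{defn}

A model is terminal and satisfies $K_{\cY} \sim 0$.
Each of its prime divisors either dominates $T$ or is the pull-back of a divisor on $T$, because this holds for $\cX$.

\begin{lem}\label{fiber}
A model $\cY$ is flat over a neighborhood of $0$, and its central fiber $Y$ is a minimal model of $X$.
Taking the strict transform on $\cY$ and restricting it to $Y$ defines an automorphism $w_{\cY}$ of $V$.
\end{lem}

\begin{proof}
Let $H_1, \dots, H_r$ be the pull-backs of the coordinate hypersurfaces through $0$, where $r=\dim T$.
The pairs $(\cX, \sum H_i)$ and $(\cY, \sum H_i)$ are crepant birational.
Every stratum of the first pair contains $X$, so the map is an isomorphism at its generic point.
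Thus the second pair is dlt, and its log canonical centers are the transforms of these strata.
By \cite[Theorem 4.16]{Ko}, each component of $\bigcap H_i \subset \cY$ is a normal log canonical center.
Hence the reduced central fiber is the strict transform of $X$, and it is normal.
Since $\cY$ is Cohen--Macaulay, it is flat along $Y$, and $Y$ is Cohen--Macaulay.
Being generically reduced, $Y$ is reduced, and $\omega_Y \cong \sO_Y$ by adjunction.

A nonzero $n$-form on $X$ gives a section of $\omega_Y$, which vanishes nowhere.
Every prime divisor on $Y$ thus has discrepancy zero over the smooth variety $X$, and so is a divisor on $X$.
It follows that $\mathrm{Cl}(Y)_{\R}$ is the quotient of $V$ by the divisors that $X \dashrightarrow Y$ contracts.

On the other hand, the restriction $V \to N^1(Y)_{\R}$ is injective.
Indeed, suppose that $D|_Y \equiv 0$ for a $\Q$-divisor $D$, and let $A$ be relatively ample on $\cY$.
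For all $k \in \Z$, the divisor $A+kD$ is ample on $Y$ and hence on the generic fiber.
So both $D$ and $-D$ are pseudo-effective on $\Xg$, and $D=0$ in $V$.
Comparing dimensions, we see that no divisor is contracted, that $Y$ is $\Q$-factorial and that $w_{\cY}$ is bijective.
\end{proof}

Note that $D \in V$ is ample on $\cY$ over a neighborhood of $0$ exactly when $w_{\cY}(D)$ is ample on $Y$.

\begin{lem}\label{wall}
Let $\cY$ be a model with central fiber $Y$.
Every elementary contraction $\pi: Y \to Z$ is the central fiber of an elementary contraction $\Pi: \cY \to \cZ$ over $T$.
If $\Pi$ is small, its flop $\cY^+$ is again a model.
\begin{enumerate}
\item If $\pi$ is small, then so is $\Pi$, the central fiber of $\cY^+$ is the flop of $\pi$, and $w_{\cY^+}=w_{\cY}$.
\item Every minimal model of $X$ is the central fiber of a model $\cY'$ with $w_{\cY'}=w_{\cY}$. Moreover, $w_{\cY} \in \GL(V_{\Z})$.
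\item Suppose that $\pi$ contracts a divisor $B$. Then $\Pi$ is small if and only if no positive multiple of $w_{\cY}^{-1}(B)$ is effective on $\Xg$. In that case the central fiber of $\cY^+$ is $Y$ again, and $w_{\cY^+}=R_{\pi} w_{\cY}$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose ample divisors which span $N^1(Z)_{\R}$.
By Lemma \ref{fiber}, multiples of their pull-backs extend to Cartier divisors $A_i$ on $\cY$.
By the Kawamata--Viehweg vanishing theorem on $Y$, sections of their positive combinations extend, so the $A_i$ are semiample over $T$.
Their sum $A$ defines a contraction $\Pi$ with central fiber $\pi$.
It is birational because $A^n \cdot Y>0$, and it is elementary because each contracted curve is orthogonal to all the $A_i$.
Its exceptional locus meets $Y$ in that of $\pi$.
In particular, a flop of $\Pi$ is an isomorphism at the generic point of $Y$, so it is a model.
Denote its central fiber by $Y^+$.

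If $\Pi$ contracts a divisor $\cB$, then $\cB$ is negative on the contracted curves.
So $\cB$ dominates $T$, and $\cB|_Y$ is a nonzero effective $\pi$-exceptional divisor.

(1) By the last remark, $\Pi$ is small.
The flop is an isomorphism at the codimension one points of $Y$, and these correspond to the codimension one points of $Y^+$ by Lemma \ref{fiber}.
Hence $w_{\cY^+}=w_{\cY}$, and a class which is anti-ample on $Y/Z$ is ample on $Y^+/Z$.

(2) The first assertion follows from (1).
For the second we may then assume that $Y=X$, so that $\cY$ is smooth over $T$.
For general $t$, the small map $X_t \dashrightarrow Y_t$ identifies the groups $\mathrm{Pic}=H^2(\cdot\,, \Z)$, and parallel transport turns this identification into $w_{\cY}$.

(3) If $\Pi$ contracts $\cB$, then $\cB|_Y$ is a positive multiple of $B$.
Conversely, an effective divisor on the generic fiber whose class is a multiple of $w_{\cY}^{-1}(B)$ has degree zero against $A^{n-1}$, so $\Pi$ contracts it.

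Suppose that $\Pi$ is small.
The only exceptional divisor of $Y^+ \to Z$ is $B$, and $Z$ is $\Q$-factorial.
Hence $-B$ is ample on $Y^+/Z$, as it is on $Y/Z$, which gives $Y^+=Y$.
Put $R=w_{\cY^+}w_{\cY}^{-1}$.
It fixes the hyperplane $\pi^*N^1(Z)_{\R}$.
Since the flop is an isomorphism along $Y \setminus B$, we have $R(B)=cB$ for some $c$.
The flop turns relatively anti-ample classes into ample ones, so $c<0$.
Finally $c=\det R=\pm 1$ by (2).
Thus $R=R_{\pi}$.
\end{proof}

\begin{prop}\label{walk}
\textup{(1)} For every model $\cY$ and every $D \in \Mov(X)$, the class $w_{\cY}^{-1}(D)$ lies in $\Mov(\Xg)$ and has volume $\vol_X(D)$.

\textup{(2)} Let $D$ be an interior point of $\Mov(\Xg)$.
Then finitely many $D$-negative flops as in Lemma \ref{wall} lead from $\cX$ to a model on which $D$ is nef over $T$.
Every model arises in this way.
\end{prop}

\begin{proof}
(1) By continuity and Lemma \ref{wall} (2), we may assume that $D$ is ample on the central fiber of $\cY$.
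Then $w_{\cY}^{-1}(D)$ is ample on the generic fiber of $\cY$, with the same top self-intersection number.

(2) Apply Theorem \ref{mmp} to $D$ on $\cX$.
No divisor is contracted: one that dominates $T$ cannot be, because $D$ is a positive combination of classes without fixed components on the generic fiber, and the others are numerically trivial over $T$.
Suppose that we have reached a model $\cY$, and let $A$ be a semiample divisor defining the next contraction.
By flatness $A^n \cdot Y>0$, so the contraction is birational on $Y$ and its flop is a model.
If the contraction is nontrivial on $Y$, it is one of those in Lemma \ref{wall}.
Otherwise it becomes an isomorphism when we shrink $T$.
To reach a given model, take $D$ relatively ample on it.
\end{proof}

\section{Deformations of exceptional divisors}
We now determine which contractions produce reflections.
Say that a divisor $B$ on $X$ \textit{persists} in a deformation if a positive multiple of its class is effective on $\Xg$.
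By semicontinuity, a divisor which persists in a universal deformation persists in every deformation.

Let $\cX$ and $\cX'$ be deformations of $X$ over $T$, and let $\mathcal{G} \subset \cX \times_T \cX'$ be a closed subset whose general fiber has pure dimension $n$.
By a \textit{limit} of $\mathcal{G}$ we mean the limit of the cycles $\mathcal{G}_t$ along a general smooth curve through $0$.
It is an effective $n$-cycle on $X \times X$, and its cohomology class is the parallel transport of $[\mathcal{G}_t]$ for general $t$ near $0$.

\begin{lem}\label{periods}
Let $g: \cX \dashrightarrow \cX'$ be a model, and suppose given an isomorphism of its central fiber with $X$.
Let $\wp'$ be the period map of the deformation $\cX'$, and let $\Gamma$ be a limit of the graph of $g$.
\begin{enumerate}
\item We have $\wp'=\Gamma_*\wp$ and $\wp=\Gamma^*\wp'$.
\item If $\cX$ is universal, then so is $\cX'$. The classifying map $\iota: (T,0) \to (T,0)$ of $\cX'$ belongs to a finite group of automorphisms which depends only on $\cX$.
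\end{enumerate}
\end{lem}

\begin{proof}
A birational map identifies holomorphic $n$-forms, whence (1).
For (2), we have $\wp=\Gamma^* \circ \wp \circ \iota$, so $\iota$ is an immersion and hence an automorphism of the germ.
There are only countably many rational subspaces of $H^n(X, \Q)$.
So for very general $t$ near $0$, the space $\Htr(X_t)$ is a constant subspace $H$, and $H$ remains a Hodge substructure at $t=0$.
It is primitive, hence polarized by the cup product.

A birational map of Calabi--Yau manifolds identifies their transcendental parts, since both pull back to that of a common resolution.
This identification preserves cup products, and it preserves integral classes in both directions.
Taking $t$ and $\iota(t)$ very general, we find that $\Gamma_*$ is an isometry of the lattice of integral classes in $H$.
It also preserves the Hodge structure at $0$, because $\Gamma$ is algebraic.
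Such isometries form a finite group.
As $\wp$ is an embedding and $\wp \circ \iota=\Gamma_* \circ \wp$, the assertion follows.
\end{proof}

\begin{lem}\label{rigid}
In the situation of Lemma \ref{periods}, suppose that $g$ induces the identity on $X$ and that $w_{\cX'}$ has finite order.
If $\wp'=\wp$, then $w_{\cX'}=\id$.
\end{lem}

\begin{proof}
The two deformations have the same classifying map.
We may thus regard $g$ as a bimeromorphic self-map of $\cX$ over a small polydisc.
For general $t$, the birational automorphism $g_t$ of $X_t$ acts on $V$ by $w_{\cX'}$.
A power of $g_t$ fixes an ample class, so it is biregular, and it has finite order because $H^0(X_t, T_{X_t})=0$.
By Baire's theorem, $g$ itself has finite order.

Near a general point $x \in X$, the map $g$ is holomorphic, fixes $X$ pointwise and commutes with the projection to $T$.
Its differential at $x$ is therefore unipotent, hence trivial.
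An automorphism of finite order can be linearized at a fixed point, so $g=\id$.
\end{proof}

The next proposition is the main step of the paper.

\begin{prop}\label{criterion}
Let $\pi: Y \to Z$ be an elementary contraction of a minimal model of $X$ which contracts a divisor $B$.
Then $B$ persists in a universal deformation of $X$ if and only if $\pi \notin \cR$.
\end{prop}

\begin{proof}
Put $B'=\pi(B)$.
For a deformation $\cX$, let $\cY$ be the model with central fiber $Y$ and $w_{\cY}=\id$, obtained by lifting a chain of flops from $X$ to $Y$.
Let $\Pi: \cY \to \cZ$ be as in Lemma \ref{wall}.

\begin{cl}
If $\dim B' \le n-3$, then $B$ persists.
\end{cl}

\begin{proof}[Proof of Claim]
This is a local Lefschetz argument; compare \cite[\S 12]{KM} and \cite[\S 3]{dFH}.
Suppose that $B$ does not persist.
After restricting to a smooth curve through $0$ and a very general point, we may assume that $T$ is a curve with local parameter $s$.
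Let $\Pi^+: \cY^+ \to \cZ$ be the flop.
Take a Cartier divisor $D$ on $\cY^+$ with $D|_Y \sim -kB$ for some $k>0$, and put $\cF=\Pi^+_*\sO_{\cY^+}(D)$.
This sheaf is reflexive because $\Pi^+$ is small.
By Kawamata--Viehweg vanishing, $\cF/s\cF$ is the ideal $\cI=\pi_*\sO_Y(-kB) \subset \sO_Z$, whose zero set is $B'$.

Localize at the generic point $z$ of $B'$.
The ring $\sO_{Z,z}$ is Cohen--Macaulay of dimension at least three, so $H^1_z(\cI) \ne 0$ and $H^2_z(\cI)=0$.
We obtain an exact sequence
$$0 \to H^1_z(\cI) \to H^2_z(\cF) \xrightarrow{\;s\;} H^2_z(\cF) \to 0.$$
Since $\cF$ is reflexive and $\dim \sO_{\cZ,z} \ge 3$, local duality shows that $H^2_z(\cF)$ has finite length.
It vanishes by Nakayama's lemma, a contradiction.
\end{proof}

From now on, $\cX$ is universal and $\dim B'=n-2$.
As $Y$ is smooth in codimension two, a general fiber of $B \to B'$ is the exceptional curve of the minimal resolution of a Du Val singularity.
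The monodromy permutes its components transitively, so the type is $A_1$ or $A_2$.
Let $j: \widetilde{B} \to X$ be a resolution of $B$ with a morphism $p: \widetilde{B} \to F$ to a smooth projective variety whose general fibers are these components.
Then $F$ is birationally a Galois cover of $B'$, with a group $\Lambda$ of order one or two.
The invariant part of $H^{n-2,0}(F)$ has dimension $p_g(B')$.
Consider the maps
$$\gamma=j_*p^*: H^{n-2,0}(F) \to H^{n-1,1}(X), \quad \rho=p_*j^*: H^{n-1,1}(X) \to H^{n-2,0}(F).$$
The components of $B \times_{B'} B$ which dominate $B'$ define $n$-dimensional subvarieties $\Gamma_{\tau} \subset X \times X$, indexed by $\tau \in \Lambda$.
Integration along the fibers of $p$ shows that $\Gamma_{\tau}^*=\gamma \tau \rho$ on $H^{n-1,1}(X)$.
An $n$-dimensional subvariety of $X \times X$ one of whose projections has dimension at most $n-2$ acts as zero on $H^{n-1,1}(X)$, because a resolution of that projection has no classes of type $(n-1,1)$ or $(1,n-1)$.
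Therefore, if $\Theta$ is the sum of $\sum a_{\tau}\Gamma_{\tau}$ and of subvarieties of the latter kind, then
\begin{equation}\tag{$*$}
\Theta^*=\gamma \circ \Bigl(\sum_{\tau \in \Lambda} a_{\tau}\tau\Bigr) \circ \rho \quad \textup{on } H^{n-1,1}(X).
\end{equation}

\medskip
\noindent\textit{Case 1: $p_g(B')=0$.}
Suppose that $B$ does not persist.
Flop $\Pi$, and then lift the chain of flops from $Y$ back to $X$.
This gives a model $g: \cX \dashrightarrow \cX'$ which induces the identity on $X$ and has $w_{\cX'}=R_{\pi}$.
Both $g$ and $g^{-1}$ are isomorphisms at all codimension one points of $X$ other than $B$.
Write a limit of the graph of $g$ as $\Gamma=\Delta_X+\Theta$.
If both projections of a component of $\Theta$ are divisors, then both are equal to $B$.
The two coordinates of a general point of such a component have the same image in $Z$, so the component is some $\Gamma_{\tau}$.
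Thus $(*)$ applies.

We show that $\Theta^*=0$ on $H^{n-1,1}(X)$.
In type $A_1$ this is clear, since $H^{n-2,0}(F)=0$.
In type $A_2$, the involution $\tau$ acts on $H^{n-2,0}(F)$ by $-1$, so it is enough to prove that $a_1=a_{\tau}$.
Restrict to the curve along which the limit is taken, and cut $\cZ$ by $n-2$ general very ample divisors.
The inverse images in $\cY$ and $\cY^+$ are smooth families of surfaces with the same central fiber $\Sigma$.
Their general fibers avoid the flopping loci, so they are isomorphic.
The limit of the graphs of these isomorphisms is
$$\Delta_{\Sigma}+\sum \bigl(a_1(C_1 \times C_1+C_2 \times C_2)+a_{\tau}(C_1 \times C_2+C_2 \times C_1)\bigr),$$
where $C_1 \cup C_2$ runs through the fibers of $B \to B'$ contained in $\Sigma$.
This cycle acts on $H^2(\Sigma, \Q)$ as an isometry, and it multiplies $C_1-C_2$ by $1-3(a_1-a_{\tau})$.
As $(C_1-C_2)^2=-6$, this integer is $\pm 1$.
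Hence $a_1=a_{\tau}$.

So $\Gamma^*$ is the identity on $H^{n,0}(X) \oplus H^{n-1,1}(X)$.
By Lemma \ref{periods}, the classifying map $\iota$ of $\cX'$ has trivial differential and finite order.
Therefore $\iota=\id$, and Lemma \ref{rigid} gives $R_{\pi}=\id$, which is absurd.

\medskip
\noindent\textit{Case 2: $p_g(B')>0$.}
The locus in $Y$ which is modified by the chain of flops to $X$ has uniruled components of dimension at most $n-2$.
Since $B'$ is not uniruled, the image of this locus does not contain $B'$.
Hence there is a neighborhood $\cZ^{\circ} \subset \cZ$ of the generic point of $B'$ such that $\Pi^{-1}(\cZ^{\circ})$ is an open subset of $\cX$.
We may assume that the fibers of $\Pi$ over $\cZ^{\circ}$ have dimension at most one.

The operator $\rho\gamma$ is induced by the cycle $(p \times p)_*(j \times j)^![\Delta_X]$ on $F \times F$.
By the choice of $\cZ^{\circ}$, the only components of this cycle that dominate a factor are graphs of elements of $\Lambda$.
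The sum of their multiplicities is $B \cdot C$, where $C$ is a general fiber of $p$.
Thus $\rho\gamma$ acts on the $\Lambda$-invariant forms by the nonzero scalar $B \cdot C$.

Suppose that $B$ persists, so that $\Pi$ contracts a divisor $\cB$.
The transform of $\cB$ in $\cX$ meets $X$ in $B$.
Let $\mathcal{G}$ be the closure in $\cX \times_T \cX$ of those components of $\cB \times_{\cZ^{\circ}} \cB$ that dominate $\Pi(\cB)$, and let $\Theta$ be a limit of $\mathcal{G}$.
Both projections map the support of $\Theta$ onto $B$.
A component which dominates $B$ is some $\Gamma_{\tau}$, because $\Pi^{-1}(\cZ^{\circ})$ is proper over $\cZ^{\circ}$.
So $(*)$ applies with $\sum a_{\tau}>0$, and $\Theta^*\gamma(\alpha) \ne 0$ for every nonzero invariant form $\alpha$.

On the other hand, $\mathcal{G}_t$ does not dominate $X_t$, so $\Theta^*$ kills the line $\wp(t)$ for all $t$ near $0$.
Differentiating at $0$ and using that $\cX$ is universal, we see that $\Theta^*$ kills $H^{n-1,1}(X)$.
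This contradiction completes the proof.
\end{proof}

\section{The movable cone and the cone conjecture}
The main results follow by combining the two preceding sections.
Two consequences will be used repeatedly.

\begin{lem}\label{inW}
For every model $\cY$ of a deformation $\cX$, we have $w_{\cY} \in W$.
If $\cX$ is universal, then every element of $W$ occurs in this way.
\end{lem}

\begin{proof}
By Lemma \ref{wall} (2), there is a model $\cX'$ with central fiber $X$ and $w_{\cX'}=w_{\cY}$.
We regard it as a deformation of $X$.
A divisorial contraction $\pi$ of the central fiber of $\cY$ leads to a flop exactly when its exceptional divisor does not persist in $\cX'$.
By Proposition \ref{criterion}, this forces $\pi \in \cR$.
The first assertion now follows from Proposition \ref{walk} (2) by induction on the number of flops.
If $\cX$ is universal, then so is $\cX'$ by Lemma \ref{periods}.
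Hence $R_{\pi}w_{\cY}$ comes from a model for every $\pi \in \cR$.
\end{proof}

\begin{lem}\label{constant}
Let $\cX$ be a deformation in which the exceptional divisor of every divisorial elementary contraction of every minimal model of $X$ persists.
Then $X$ and $\Xg$ have the same movable and pseudo-effective cones.
If $\cL$ is a line bundle on $\cX$ whose restriction $L$ to $X$ is big, then $h^0(X_t, \cL_t)$ is constant near $0$.
\end{lem}

\begin{proof}
Only the flops of Lemma \ref{wall} (1) occur, so Proposition \ref{walk} gives $\Mov(\Xg)=\Mov(X)$.
Write $L \sim_{\Q} M+N$ as in Lemma \ref{zariski}, and take $k$ sufficiently divisible.
Kawamata--Viehweg vanishing, applied on a model on whose central fiber $M$ is nef, gives $h^0(\Xg, kM)=h^0(X, kM)$.
The class $kN$ is effective on $\Xg$ by assumption.
Hence $h^0(\Xg, \cL^{k}) \ge h^0(X, L^{k})$, and equality holds by semicontinuity.
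In particular the big cones agree, and so do their closures.

It remains to pass from $L^k$ to $L$, and for this we may restrict to a disc through $0$.
Let $S_1, \dots, S_m$ be sections of $\cL^k$ which extend a basis of $H^0(X, L^k)$.
They define a singular metric $(\sum |S_i|^2)^{-1/k}$ on $\cL$ with semipositive curvature, and every section of $L$ is bounded for this metric.
The Ohsawa--Takegoshi theorem, in the form of \cite[Theorem 3.1]{Si}, says that every square integrable section of $\omega_X \otimes L$ extends to a section of $\omega_{\cX} \otimes \cL$.
Since $\omega_{\cX}$ is trivial, all sections of $L$ extend.
\end{proof}

\begin{thm}\label{chambers}
Let $\Xg$ be a very general fiber of a universal deformation of $X$.
Then $W \subseteq \GL(V_{\Z})$,
$$\Mov(\Xg)=\overline{\bigcup_{w \in W} w\,\Mov(X)},$$
and the cones $w\,\Mov(X)$ have pairwise disjoint interiors.
We have $\vol_{\Xg}(wD)=\vol_X(D)$ for all $w \in W$ and $D \in \Mov(X)$.
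Moreover, the following conditions are equivalent:
\begin{enumerate}
\item[(a)] $\cR=\emptyset$;
\item[(b)] $X$ and $\Xg$ have the same movable cone;
\item[(c)] $X$ and $\Xg$ have the same pseudo-effective cone.
\end{enumerate}
\end{thm}

\begin{proof}
The integrality and the two formulas follow from Lemma \ref{wall} (2), Proposition \ref{walk} and Lemma \ref{inW}.
Suppose that the interiors of $w^{-1}\Mov(X)$ and $v^{-1}\Mov(X)$ meet.
By Lemma \ref{wall} (2), a general class in the intersection is relatively ample on models $\cY$ and $\cY'$ with $w_{\cY}=w$ and $w_{\cY'}=v$.
Then $\cY=\cY'$, so $w=v$.

Thus (a) and (b) are equivalent, and (a) implies (c) by Proposition \ref{criterion} and Lemma \ref{constant}.
Now let $\pi \in \cR$ have exceptional divisor $B$, and take a model $\cX'$ with central fiber $X$ and $w_{\cX'}=R_{\pi}$.
If $B$ were pseudo-effective on $\Xg$, then semicontinuity in the family $\cX'$ would make $R_{\pi}(B)=-B$ pseudo-effective on $X$.
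So (c) implies (a).
\end{proof}

\begin{thm}\label{hodge}
Let $\cX \to T$ be a deformation of $X$ such that $\wp(t) \subset \Htr(X) \otimes \C$ for all $t$ near $0$.
Then $X$ and $\Xg$ have the same movable and pseudo-effective cones, and $h^0(X_t, \cL_t)$ is constant near $0$ for every line bundle $\cL$ on $\cX$ which is big on $X$.
\end{thm}

\begin{proof}
We check the hypothesis of Lemma \ref{constant}.
If it fails for a contraction $\pi$, then Lemma \ref{wall} provides a model $\cX'$ with central fiber $X$ and $w_{\cX'}=R_{\pi}$.
A limit of the graph of $\cX \dashrightarrow \cX'$ has the form $\Delta_X+\Theta$, where no component of $\Theta$ dominates $X$.
The kernel of $\Theta_*$ is a Hodge substructure whose complexification contains $H^{n,0}(X)$, so it contains $\Htr(X)$.
Therefore $\wp'=\wp$ by Lemma \ref{periods}, which contradicts Lemma \ref{rigid}.
\end{proof}

\begin{thm}\label{cone}
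Consider a smooth projective family of Calabi--Yau manifolds over a connected base.
If the movable cone conjecture holds for one fiber, then it holds for all fibers.
\end{thm}

\begin{proof}
Let $\cX \to T$ be a universal deformation of a fiber $X$.
The nearby fibers of the given family occur in $\cX$ at points close to $0$, where $\cX$ is again universal.
So it suffices to prove that the conjecture holds for $X$ if and only if it holds for $\Xg$.

Let $G_0$ and $G$ be the images of $\Bir(X)$ and $\Bir(\Xg)$ in $\GL(V_{\Z})$.
The group $G$ does not depend on the very general fiber, because any two such fibers are conjugate under an automorphism of $\C$, compatibly with their identifications with $V$.
The group $G_0$ permutes $\cR$, so it normalizes $W$.
By Theorem \ref{chambers}, the group $\widehat{G}=WG_0$ preserves $\Mov(\Xg)$.

\begin{cl}
$G$ is a subgroup of finite index in $\widehat{G}$.
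\end{cl}

\begin{proof}[Proof of Claim]
A birational automorphism of $\Xg$ spreads out over a variety that dominates $T$.
Its action on $V$ is therefore that of a birational automorphism $h$ of $\cX \times_T T'$ over $T'$, where $T'$ is a smooth curve with a point lying over $0$.
The total space is smooth with trivial canonical divisor, so $h$ is small.
Hence $h$ is a model, and it restricts to some $h_0 \in \Bir(X)$.
By Lemma \ref{inW}, $h_0^*h_* \in W$.
This shows that $G \subseteq \widehat{G}$.

Conversely, write $u \in \widehat{G}$ as $u=h_{0*}w$ with $h_0 \in \Bir(X)$ and $w \in W$.
By Lemmas \ref{wall} and \ref{inW}, there is a model $\cX'$ with $w_{\cX'}=w$ whose central fiber is the minimal model $h_0: X \dashrightarrow X$.
Let $\iota_u$ be its classifying map.
For general $t$ near $0$, we obtain a birational map $X_t \dashrightarrow X_{\iota_u(t)}$ which acts on $V$ by $u$.
Thus $\iota_u=\iota_v$ implies $v^{-1}u \in G$.
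By Lemma \ref{periods}, there are only finitely many possibilities for $\iota_u$.
\end{proof}

By the claim and Theorem \ref{looijenga}, the conjecture for $\Xg$ is equivalent to the same statement for the action of $\widehat{G}$ on $\Mov^+(\Xg)$.

Assume that $G_0P=\Mov^+(X)$ for a rational polyhedral cone $P$.
Let $D$ be an interior point of $\Mov(\Xg)$.
By Proposition \ref{walk} and Lemma \ref{inW}, there is a $w \in W$ such that $wD$ is nef and big on a minimal model of $X$.
Then $wD \in \Mov^+(X)$ by Theorem \ref{mmp}.
Hence $\widehat{G}P$ contains the interior of $\Mov(\Xg)$, and the conjecture holds for $\Xg$.

Assume conversely that it holds for $\Xg$.
Put $\xi(D)=A^{n-1} \cdot D$ for a relatively ample divisor $A$ on $\cX$, and let
$$P=\{D \in \Mov^+(\Xg) \mid \xi(uD) \ge \xi(D) \textup{ for all } u \in \widehat{G}\}.$$
By Theorem \ref{looijenga}, $P$ is rational polyhedral and $\widehat{G}P=\Mov^+(\Xg)$.
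For $\pi \in \cR$ we have $\xi(B)>0$ and $B \cdot C<0$, so the inequality for $u=R_{\pi}$ says that $D \cdot C \ge 0$.
Apply Proposition \ref{walk} (2) to an interior point $D$ of $P$.
If a flop as in Lemma \ref{wall} (3) occurred, the first one would give a $\pi \in \cR$ with $D \cdot C<0$.
So none occurs, and $D \in \Mov(X)$.
Thus $P \subseteq \Mov^+(X)$.

Every interior point of $\Mov(X)$ lies in $wgP \subseteq w\,\Mov(X)$ for some $w \in W$ and $g \in G_0$, and then $w=\id$ by Theorem \ref{chambers}.
Hence $G_0P$ contains the interior of $\Mov(X)$, and Theorem \ref{looijenga} gives the conjecture for $X$.
\end{proof}

\begin{rem}
Theorem \ref{cone} reduces the movable cone conjecture to one member of each deformation class, but it does not prove the conjecture itself.
Our argument also says nothing about the companion conjecture for the nef cone when $n \ge 4$.
In Lemma \ref{wall} (1), the contraction $\Pi$ might be an isomorphism on the general fiber, so that the nef cone jumps although no divisor is involved.
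\end{rem}

\end{document}
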